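\documentclass[10pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{djr}{Theorem (Dimitrov--Januszewski--Raghuram)}

\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\cO{\mathcal O}
\def\fa{\mathfrak a}
\def\fd{\mathfrak d}
\def\fp{\mathfrak p}
\def\Nm{\mathbf N}
\def\Sym{\operatorname{Sym}}
\def\GL{\mathrm{GL}}
\def\SL{\mathrm{SL}}
\def\Gal{\operatorname{Gal}}

\title{Non-vanishing twists of odd symmetric power $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f$ be a non-CM newform of even weight $k\ge4$ and trivial character. We prove that every odd symmetric power $L$-function of $f$ has infinitely many Dirichlet twists with non-zero central value. The same holds after tensoring with any Artin representation of the Galois group of a totally real field. The known $p$-adic approach to such statements assumes a suitable ordinary prime. We remove this assumption by an auxiliary function argument applied to two real quadratic base changes of $f$.
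\end{abstract}

\maketitle

\section{Introduction and main results}\label{sec:intro}

Let $f=\sum_{m\ge1}a_mq^m$ be a normalized newform on $\Gamma_0(N)$ of even weight $k\ge4$, and let $\Q_f$ be the number field generated by its coefficients. For a prime $\ell\nmid N$ write
\[
a_\ell=\ell^{(k-1)/2}(\alpha_\ell+\alpha_\ell^{-1}),\qquad |\alpha_\ell|=1 .
\]
Given an integer $n\ge1$, an Artin representation $\rho$ over $\Q$ and a Dirichlet character $\chi$, consider the Euler product
\begin{equation}\label{euler}
L(s,\Sym^nf\otimes\rho\otimes\chi)=\prod_\ell\prod_{i=0}^n\det\bigl(1-\alpha_\ell^{\,n-2i}\chi(\ell)\rho(\mathrm{Frob}_\ell)\,\ell^{-s}\bigr)^{-1},
\end{equation}
taken over the primes $\ell\nmid N$ at which $\rho$ is unramified. Its central point is $s=\frac12$. Our main result is the following.

\begin{theorem}\label{main}
Assume that $f$ has no complex multiplication. Let $n\ge1$ be odd, and let $\rho$ be a complex representation of $\Gal(F/\Q)$, where $F$ is a totally real Galois number field. Then there are infinitely many primes $p$ with the following property: for all but finitely many Dirichlet characters $\chi$ of $p$-power conductor, the meromorphic continuation of~\eqref{euler} is holomorphic and non-zero at $s=\frac12$.

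In particular, for every odd $n$ and every integer $A\ge1$ there are infinitely many $\chi$ of conductor prime to $A$ such that
\[
L(\tfrac12,\Sym^nf\otimes\chi)\ne0 .
\]
\end{theorem}

Every unitary cuspidal representation of $\GL_d$ over $\Q$ is expected to have a Dirichlet twist with non-zero central value. This was proved for $d=2$ by Rohrlich~\cite{Ro}, for $d=3$ by Luo~\cite{Luo}, and for $d=4$ by Radziwi\l\l\ and Yang~\cite{RY}. For $d\ge5$ the general results~\cite{BR,Luo} concern points away from the centre. By Newton and Thorne~\cite{NT}, $\Sym^nf$ is cuspidal on $\GL_{n+1}$. For trivial $\rho$ the results just quoted therefore cover $n\le3$, and Theorem~\ref{main} settles the question for all odd $n$.

The closest earlier work is that of Dimitrov, Januszewski and Raghuram~\cite{DJR}, which builds on Ash and Ginzburg~\cite{AG}. They use $p$-adic $L$-functions to produce non-vanishing twists of symplectic cohomological representations of $\GL_{2r}$, under the hypothesis that the representation is unramified and ordinary at $p$. Their theorem is recalled in Section~\ref{sec:L} and supplies the $p$-adic part of our proof. What we add is that its hypothesis can always be met in the situation of Theorem~\ref{main}.

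Call a prime $p\nmid N$ \emph{ordinary} for $f$ if $a_p$ is a unit at some place of $\Q_f$ above $p$. For example, Ramanujan's form $\Delta$ is not ordinary at $2,3,5,7$, but it is ordinary at $11$ because $\tau(11)=534612\equiv1\pmod{11}$. Such a computation deals with one form at a time. Even for $\Delta$, no finite list of primes suffices for Theorem~\ref{main}, since $p$ has to avoid $A$ and the ramification of $\rho$. In weight $k\ge4$ Deligne's bound is too weak to produce ordinary primes (see~\cite{Go} for this problem), and we know of no published proof that they exist for every $f$. We therefore prove what we need.

\begin{proposition}\label{ord}
Every newform on $\Gamma_0(N)$ of even weight $k\ge4$ has infinitely many ordinary primes.
\end{proposition}

Here is the idea. If $p$ divides $a_p$ for almost all $p$, then, after removing finitely many Euler factors, $f$ has a primitive with integral coefficients. Forms with this property are called magnetic in~\cite{PZ}. We pass to the base change of $f$ to a real quadratic field $K$, integrate it in one variable and restrict to the diagonal. The result is a $q$-series with integral coefficients of polynomial growth. Modulo every large prime $p$ inert in $K$, it is a modular form of weight $O(p^2)$. Near the cusp $0$, however, it oscillates with a period determined by the units of $K$. Two fields give two incommensurable periods, and so two series that are independent over the quasimodular forms. An auxiliary function shows that this is incompatible with the congruences. That function is built by Siegel's lemma, as in Nesterenko's work~\cite{Ne} on $E_2,E_4,E_6$. Its leading coefficient is then divisible by too many primes, a device familiar from the study of pseudo-polynomials~\cite{Ha}.

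Our method does not treat $k=2$, where the centre is the only critical point, or even $n$, where the centre is not critical.

\bigskip

Section~\ref{sec:lemmas} contains the congruences and the asymptotics for the series just described. They are combined in Section~\ref{sec:ord} to prove Proposition~\ref{ord}. Theorem~\ref{main} is deduced in Section~\ref{sec:L}.

\section{Lemmas on integrals of real quadratic base changes}\label{sec:lemmas}

Let $K\subset\R$ be one of the fields $\Q(\sqrt2)$, $\Q(\sqrt5)$, both of which have narrow class number one. We write $\nu\mapsto\nu'$ for its conjugation, $\fd$ for its different, $d_K$ for its discriminant and $\varepsilon>1$ for its fundamental unit. Put $B=\Q_f(\sqrt2,\sqrt5)$ and let $\cO$ be the ring of integers of $B$. Throughout, $q=e^{2\pi i\tau}$, and $E_j$ is the level one Eisenstein series of weight $j$ with constant term $1$.

The base change of $f$ to $K$ is a Hilbert newform of weight $(k,k)$ and trivial character~\cite{DN,La}. It is cuspidal because a form of weight at least $2$ is not induced from a real quadratic field. Its Hecke eigenvalues $a(\fa)$ are multiplicative, and for a prime $\fp$ above $p\nmid10N$
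\begin{equation}\label{hecke}
\sum_{j\ge0}a(\fp^j)T^j=\frac1{1-a(\fp)T+(\Nm\fp)^{k-1}T^2},\qquad
a(\fp)=\begin{cases}a_p&\text{if $p$ splits},\\ a_p^2-2p^{k-1}&\text{if $p$ is inert.}\end{cases}
\end{equation}

Fix a positive multiple $M$ of $30N$. For totally positive $\nu\in\fd^{-1}$ put $c(\nu)=a(\nu\fd)$ if $\nu\fd$ is prime to $M$, and $c(\nu)=0$ otherwise. Define
\[
g(z_1,z_2)=\sum_\nu c(\nu)\,e^{2\pi i(\nu z_1+\nu'z_2)} .
\]
This is the base change with its Euler factors at the primes dividing $M$ removed, so it is a linear combination of oldforms. Hence $g$ is a cusp form of weight $(k,k)$ on $\Gamma_0(N_1\cO_K)\subset\SL_2(\cO_K)$ for some positive integer $N_1$, which we take to be the same for both fields. It is non-zero, since $c(\nu)=1$ when $\nu$ is a totally positive generator of $\fd^{-1}$. The object of this section is the series
\begin{equation}\label{defG}
G(\tau)=\sum_\nu\frac{c(\nu)}{\nu}\,q^{\nu+\nu'}\;\in\;B[[q]] .
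\end{equation}
There are $O(m)$ indices $\nu$ of trace $m$, and they satisfy $1/(d_Km)\le\nu,\nu'\le m$. Thus the coefficients of $G$, together with all their conjugates, grow at most polynomially.

\begin{lemma}\label{integral}
Assume that $a_p\in p\cO$ for all primes $p\nmid M$. Then
\begin{itemize}
\item[(i)] $G\in\cO[[q]]$;
\item[(ii)] if $p\nmid M$ is inert in $K$, then in $\cO[1/M][[q]]$ we have
\[
G\equiv H_p\pmod p,\qquad\text{where}\quad H_p=\sum_\nu c(\nu)\,\nu^{p-2}(\nu')^{p-1}q^{\nu+\nu'} .
\]
\end{itemize}
\end{lemma}

\begin{proof}
For $\fp\nmid M$, formula~\eqref{hecke} shows that $\Nm\fp$ divides $a(\fp)$. As $k-1\ge2$, induction gives $(\Nm\fp)^j\mid a(\fp^j)$. Hence $\Nm(\nu\fd)=d_K\nu\nu'$ divides $c(\nu)$, and both factors on the right of
\begin{equation}\label{factor}
\frac{c(\nu)}\nu=\frac{c(\nu)}{\Nm(\nu\fd)}\cdot d_K\nu'
\end{equation}
belong to $\cO$. This proves~(i).

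The term of $H_p$ indexed by $\nu$ is the corresponding term of $G$ multiplied by $(\nu\nu')^{p-1}$. If $p\nmid\Nm(\nu\fd)$, this multiplier is $1$ modulo $p$. If $p\mid\Nm(\nu\fd)$, then $p$ divides $d_K\nu'$ because $p$ is inert, and both terms vanish modulo $p$ by~\eqref{factor}.
\end{proof}

\begin{lemma}\label{modular}
For every prime $p\nmid M$ the series $H_p$ is congruent modulo $p$ to a modular form on $\Gamma_0(N_1)$ of weight $2k+(2p-3)(p+1)$ with $p$-integral coefficients in $B$.
\end{lemma}

\begin{proof}
Put $\theta=\frac1{2\pi i}\frac\partial{\partial z}$ and $X=-1/(4\pi\operatorname{Im}z)$. The Maass--Shimura operator $\theta+\kappa X$ takes functions transforming with weight $\kappa$ to functions transforming with weight $\kappa+2$. Its $a$th iterate, starting from weight $k$, is
\[
\sum_{j=0}^a\binom aj\frac{(k+a-1)!}{(k+a-1-j)!}\,X^j\theta^{a-j},
\]
see~\cite{Sh}. Apply to $g$ the iterate of order $p-2$ in $z_1$ and the iterate of order $p-1$ in $z_2$, and then set $z_1=z_2=\tau$. With $e=2p-3$, the result $H^*$ transforms with weight $2k+2e$ under $\Gamma_0(N_1)$. It is a polynomial in $X$ of degree at most $e$ with coefficients in $\cO[1/M][[q]]$, and its constant term is $H_p$. Since $6\mid M$, we can write
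\[
H^*=\sum_{j=0}^eh_j\,(E_2+12X)^j,\qquad h_j\in\cO[1/M][[q]] .
\]
The function $E_2+12X$ transforms with weight $2$, and its powers are linearly independent over the holomorphic functions. Therefore $h_j$ transforms with weight $2k+2e-2j$. Its coefficients grow polynomially, so it is holomorphic at every cusp. Finally, $E_{p-1}$ and $E_{p+1}$ are $p$-integral and satisfy $E_{p-1}\equiv1$ and $E_{p+1}\equiv E_2\pmod p$, see~\cite{Se}. Thus
\[
H_p=\sum_{j=0}^eh_jE_2^j\equiv\sum_{j=0}^eh_jE_{p+1}^{\,j}E_{p-1}^{\,e-j}\pmod p,
\]
and each term on the right has weight $2k+e(p+1)$.
\end{proof}

The next two lemmas make no assumption on the divisibility of $a_p$.

\begin{lemma}\label{periodic}
There is a non-constant continuous function $\varphi:\R\to\C$ of period $2\log\varepsilon$ such that
\[
y\,G(iy)-\varphi(\log y)\to0\qquad\text{as }y\to0^+ .
\]
\end{lemma}

\begin{proof}
Termwise integration gives $G(iy)=2\pi\int_y^\infty g(it,iy)\,dt$. We shall compare this with the integral from $0$ to $\infty$, using the expansion of $g$ at the cusp $0$:
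\[
\tilde g(z_1,z_2)=(z_1z_2)^{-k}g(-1/z_1,-1/z_2)=\sum_\nu\tilde c(\nu)\,e^{2\pi i(\nu z_1+\nu'z_2)} .
\]
Here $\nu$ runs over the totally positive elements of $\Lambda=N_1^{-1}\fd^{-1}$. Choose $b>0$ such that $|\nu\nu'|\ge b$ for all non-zero $\nu\in\Lambda$.

We first check that for every $s>0$
\begin{equation}\label{absconv}
\sum_\nu|\tilde c(\nu)|\,\nu^{1-k}e^{-2\pi\nu's}<\infty .
\end{equation}
Since $\tilde g$ is a cusp form, $(\operatorname{Im}z_1\operatorname{Im}z_2)^{k/2}|\tilde g|$ is bounded. Parseval's identity at $\operatorname{Im}z_1=1/U$, $\operatorname{Im}z_2=1/V$ shows that the sum of $|\tilde c(\nu)|^2$ over the box $0<\nu\le U$, $0<\nu'\le V$ is $O((UV)^k)$. This box contains no point of $\Lambda$ if $UV<b$. In general it contains $O(UV)$ points, because any axis-parallel box of area less than $b$ contains at most one. By Cauchy--Schwarz, the sum of $|\tilde c(\nu)|$ over the box is $O((UV)^{(k+1)/2})$. Letting $U$ and $V$ run over the integral powers of $2$, we bound the sum in~\eqref{absconv} by a constant times
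\[
\sum_VV^{k-1}e^{-\pi Vs}\sum_{U\ge b/V}(UV)^{(3-k)/2},
\]
which is finite because $k>3$.

We have $g(it,iy)=(ty)^{-k}\tilde g(i/t,i/y)$. Substituting $v=1/t$ and integrating termwise, as~\eqref{absconv} permits, we get a continuous function
\begin{equation}\label{Phi}
\Phi(y)=2\pi\int_0^\infty g(it,iy)\,dt=\frac{(k-2)!}{(2\pi)^{k-2}}\;y^{-k}\sum_\nu\tilde c(\nu)\,\nu^{1-k}e^{-2\pi\nu'/y} .
\end{equation}
For $v\ge s\ge1$ we have $\nu v+\nu's\ge\frac12(\nu+\nu')+\sqrt{bvs}$, and so $\tilde g(iv,is)=O(e^{-2\pi\sqrt{bvs}})$. With $s=1/y$ it follows that
\[
\Phi(y)-G(iy)=2\pi s^k\int_s^\infty\tilde g(iv,is)\,v^{k-2}\,dv\;\to\;0\qquad\text{as }y\to0^+ .
\]
Since $c(\varepsilon^2\nu)=c(\nu)$, we have $g(\varepsilon^2z_1,\varepsilon^{-2}z_2)=g(z_1,z_2)$ and therefore $\Phi(\varepsilon^{-2}y)=\varepsilon^2\Phi(y)$. Thus $\varphi(u)=e^u\Phi(e^u)$ has period $2\log\varepsilon$ and gives the required approximation.

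Suppose that $\varphi$ is constant. By~\eqref{Phi}, the sum $\sum_\nu\tilde c(\nu)\nu^{1-k}e^{-2\pi\nu's}$ is then a constant multiple of $s^{1-k}$. So for some $\beta\in\C$ and all $s>0$
\[
\sum_\nu\tilde c(\nu)\,\nu^{1-k}e^{-2\pi\nu's}=\beta\int_0^\infty x^{k-2}e^{-2\pi xs}\,dx .
\]
After replacing $s$ by $s+1$, both sides are Laplace transforms of finite complex measures on $[0,\infty)$. These measures must coincide. The one on the right has no atoms, and the numbers $\nu'$ are distinct, so every $\tilde c(\nu)$ vanishes. This contradicts $g\ne0$.
\end{proof}

From now on, $G_1$ and $G_2$ denote the series~\eqref{defG} for $\Q(\sqrt2)$ and $\Q(\sqrt5)$ respectively, and $\varphi_1,\varphi_2$ denote the associated periodic functions.

\begin{lemma}\label{indep}
The series $E_2,E_4,E_6,G_1,G_2$ are algebraically independent over $\C$.
\end{lemma}

\begin{proof}
The independence of $E_2,E_4,E_6$ is classical. Let $Q\in\C[E_2,E_4,E_6]$ be non-zero. The identities
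\[
E_2(iy)=-y^{-2}E_2(i/y)+\frac6{\pi y},\qquad E_4(iy)=y^{-4}E_4(i/y),\qquad E_6(iy)=-y^{-6}E_6(i/y)
\]
express $Q(iy)$ as a non-zero polynomial in $1/y$ whose coefficients are convergent power series in $e^{-2\pi/y}$. Hence, as $y\to0^+$, $Q(iy)$ is asymptotic to a non-zero multiple of $y^{-a}e^{-2\pi h/y}$ for some integers $a,h\ge0$.

Suppose that $\sum_{j,l}Q_{jl}G_1^jG_2^l=0$, where the $Q_{jl}\in\C[E_2,E_4,E_6]$ are not all zero. On the imaginary axis this reads
\[
\sum_{j,l}y^{-j-l}Q_{jl}(iy)\,\bigl(yG_1(iy)\bigr)^j\bigl(yG_2(iy)\bigr)^l=0 .
\]
Divide by one of the coefficients $y^{-j-l}Q_{jl}(iy)$ whose order of magnitude is largest. All coefficients then have finite limits $c_{jl}$ as $y\to0^+$, and one of these limits is $1$. Since $\varphi_1$ and $\varphi_2$ are bounded, Lemma~\ref{periodic} gives
\[
\sum_{j,l}c_{jl}\,\varphi_1(u)^j\varphi_2(u)^l\to0\qquad\text{as }u\to-\infty .
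\]
The periods $T_1=2\log(1+\sqrt2)$ and $T_2=2\log\frac{1+\sqrt5}2$ have irrational ratio, because the two fields have no common units other than $\pm1$. Every half-line therefore has dense image in $\R/T_1\Z\times\R/T_2\Z$. It follows that the non-zero polynomial $\sum c_{jl}Y_1^jY_2^l$ vanishes on $\varphi_1(\R)\times\varphi_2(\R)$. This is impossible, since both factors are infinite sets.
\end{proof}

\section{Proof of Proposition~\ref{ord}}\label{sec:ord}

Besides the lemmas above we use Sturm's bound~\cite{St}. Put $I=[\SL_2(\Z):\Gamma_0(N_1)]$ and let $\lambda$ be a prime of $B$. The bound says that if a modular form of weight $W$ on $\Gamma_0(N_1)$ has $\lambda$-integral coefficients in $B$, and those of index at most $WI/12$ vanish modulo $\lambda$, then all of them do.

\begin{proof}[Proof of Proposition~\ref{ord}]
Suppose that $f$ has only finitely many ordinary primes. Choose $M$ divisible by all of them, by $30N$ and by the discriminant of $\Q_f$. For $p\nmid M$, the number $a_p$ lies in every prime of $\Q_f$ above $p$, and $p$ is unramified in $\Q_f$. Hence $a_p\in p\cO$, and Lemma~\ref{integral} applies. Below, $C_1,C_2,\dots$ and the implied constants are positive and depend only on $f$ and $M$. The \emph{size} of an algebraic number is the largest absolute value of its conjugates.

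Assign to $E_2,E_4,E_6,G_1,G_2$ the formal weights $2,4,6,2k-2,2k-2$, and let $w$ be a large even integer. There are $\asymp w^4$ monomials of formal weight $w$ in these five series: the last four exponents can be chosen freely up to a fixed multiple of $w$, and they determine the exponent of $E_2$. Each monomial lies in $\cO[[q]]$ and has at most $w$ factors, so its $m$th coefficient has size at most $(m+2)^{C_1w}$.

We look for a linear combination $R$ of these monomials, with coefficients in $\Z$, whose terms of index less than $C_2w^4$ vanish. Written in a $\Z$-basis of $\cO$, this is a homogeneous linear system with integer coefficients bounded by $w^{O(w)}$. If $C_2$ is small enough, there are at least twice as many unknowns as equations. Siegel's lemma then gives a non-zero solution bounded by $w^{O(w)}$. By Lemma~\ref{indep} the resulting series is not zero, so
\begin{equation}\label{lead}
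R=\gamma\,q^m+\cdots,\qquad0\ne\gamma\in\cO,\qquad m\ge C_2w^4 .
\end{equation}
As $m\ge w$, the bounds above yield
\begin{equation}\label{upper}
\log|\Nm_{B/\Q}(\gamma)|\ll w\log m .
\end{equation}

Now let $p\nmid M$ be a prime with $p\equiv3\pmod{40}$. It is inert in both $\Q(\sqrt2)$ and $\Q(\sqrt5)$. By Lemmas~\ref{integral} and~\ref{modular} and the congruence $E_2\equiv E_{p+1}$, each of our five series is congruent modulo $p$ to a $p$-integral modular form on $\Gamma_0(N_1)$. The weights of these forms are
\[
p+1,\quad4,\quad6,\quad2k+(2p-3)(p+1),\quad2k+(2p-3)(p+1).
\]
Each is congruent modulo $p-1$ to the corresponding formal weight, and is at most $p^2$ times that weight. Multiplying each monomial by a suitable power of $E_{p-1}\equiv1$, we see that $R$ is congruent modulo $p$ to a $p$-integral modular form of weight exactly $p^2w$.

If $p^2wI/12<m$, then Sturm's bound shows that this form vanishes modulo every $\lambda\mid p$. In particular $p$ divides the non-zero integer $\Nm_{B/\Q}(\gamma)$. Since $m/w\ge C_2w^3$ is large, the prime number theorem in arithmetic progressions gives
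\[
\log|\Nm_{B/\Q}(\gamma)|\;\ge\sum_{\substack{p^2<12m/(wI)\\ p\equiv3\ (40),\ p\nmid M}}\log p\;\gg\;\sqrt{m/w} .
\]
Comparing with~\eqref{upper}, we obtain $\sqrt m/\log m\ll w^{3/2}$. On the other hand, \eqref{lead} implies $\sqrt m/\log m\gg w^2/\log w$. For large $w$ this is a contradiction.
\end{proof}

\section{Non-vanishing of the central values}\label{sec:L}

Let $F'$ be a totally real field and $\Pi$ a unitary cuspidal representation of $\GL_{2r}$ over $F'$. Assume that $\Pi$ is cohomological of the same weight $\mu=(\mu_1\ge\dots\ge\mu_{2r})$ at every real place, with $\mu_i=-\mu_{2r+1-i}$. Fix a valuation $v$ of $\overline\Q\subset\C$ above $p$. We say that $\Pi$ is \emph{unramified and ordinary at $p$} if, for every $\fp\mid p$, the component $\Pi_\fp$ is unramified and its Satake parameters $\beta_1,\dots,\beta_{2r}$ can be numbered so that
\begin{equation}\label{orddef}
v(\beta_i)=\Bigl(\mu_i+\frac{2r+1-2i}2\Bigr)\,v(\Nm\fp),\qquad1\le i\le2r .
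\end{equation}
The following is a special case of~\cite[Theorem~A]{DJR}, where only ordinarity for the parabolic subgroup of type $(r,r)$ is required.

\begin{djr}
Suppose that $\Pi$ admits a Shalika model, that $\mu_r>\mu_{r+1}$, and that $\Pi$ is unramified and ordinary at $p$. Then
\[
L\bigl(\tfrac12,\Pi\otimes(\chi\circ\Nm_{F'/\Q})\bigr)\ne0
\]
for all but finitely many Dirichlet characters $\chi$ of $p$-power conductor.
\end{djr}

We also use the criterion of Jacquet and Shalika~\cite{JS90}. If $\eta^r$ is the central character of $\Pi$ and the partial $L$-function $L^S(s,\Pi,\wedge^2\otimes\eta^{-1})$ has a pole at $s=1$, then $\Pi$ has a Shalika model with respect to $\eta$.

Local factors of unitary cuspidal representations of general linear groups are finite and non-zero at $s=\frac12$, and so are the factors of~\eqref{euler}. We may therefore add or omit finitely many of them.

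\begin{proof}[Proof of Theorem~\ref{main}]
Since $f$ has no complex multiplication, the symmetric powers of its $\ell$-adic representations remain irreducible on every open subgroup~\cite{Ri}. They form regular, totally odd, essentially self-dual compatible systems. By potential automorphy~\cite[Theorem~5.4.1]{BLGGT}, finitely many such systems become simultaneously automorphic over some totally real extension of $F$ that is Galois over $\Q$. We replace $F$ by such an extension for the symmetric powers of exponent $1\le j\le2n$.

Let $F'\subset F$ be a subfield with $\Gal(F/F')$ solvable. Automorphy descends to $F'$ by~\cite[Lemma~2.2.2]{BLGGT}. We obtain unitary cuspidal representations $\Pi_{j,F'}$ of $\GL_{j+1}$ over $F'$, for $1\le j\le2n$. At almost every prime $\fp$, lying above $p$ with residue degree $h$, their Satake parameters are
\begin{equation}\label{satake}
\alpha_p^{\,h(j+2-2i)},\qquad1\le i\le j+1 .
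\end{equation}
The Hodge--Tate weights show that $\Pi_{n,F'}$ has infinitesimal character $\bigl((n+2-2i)\frac{k-1}2\bigr)_i$ at each real place. Put $n+1=2r$. As $k$ is even, $\Pi_{n,F'}$ is regular algebraic, and hence cohomological~\cite{Cl} of weight
\begin{equation}\label{mu}
\mu_i=(n+2-2i)\Bigl(\frac k2-1\Bigr),\qquad1\le i\le2r .
\end{equation}
In particular $\mu_r-\mu_{r+1}=k-2>0$.

Let $\psi$ be a Hecke character of $F'$ of finite order, and put $\Pi=\Pi_{n,F'}\otimes\psi$. It is cohomological of the same weight, and its central character is $\psi^{2r}$. For representations of $\SL_2$ we have $\wedge^2\Sym^n=\bigoplus_{j=0}^{r-1}\Sym^{4j}$. For a sufficiently large finite set of places $S$ this gives
\[
L^S(s,\Pi,\wedge^2\otimes\psi^{-2})=\zeta^S_{F'}(s)\prod_{j=1}^{r-1}L^S(s,\Pi_{4j,F'}) .
\]
The factors with $j\ge1$ are holomorphic and non-zero at $s=1$ by~\cite{JS76}. The product therefore has a pole there, and $\Pi$ admits a Shalika model.

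By Brauer's theorem, $\rho=\sum_tn_t\operatorname{Ind}_{F_t}^{\Q}\psi_t$ as a virtual representation. Here the sum is finite, $n_t\in\Z$, each $\Gal(F/F_t)$ is solvable, and $\psi_t$ is a character of that group, which we view as a Hecke character of $F_t$. Put $\Pi^{(t)}=\Pi_{n,F_t}\otimes\psi_t$. Up to finitely many Euler factors,
\begin{equation}\label{brauer}
L(s,\Sym^nf\otimes\rho\otimes\chi)=\prod_tL\bigl(s,\Pi^{(t)}\otimes(\chi\circ\Nm_{F_t/\Q})\bigr)^{n_t},
\end{equation}
and each of the $L$-functions appearing on the right is entire.

None of these choices depends on a prime $p$. By Proposition~\ref{ord}, there are infinitely many ordinary primes $p$ above which all $\Pi_{n,F_t}$ and $\psi_t$ are unramified and~\eqref{satake} holds. Take such a $p$, and choose $v$ with $v(p)=1$ and $v(a_p)=0$. The roots of $T^2-a_pT+p^{k-1}$ have valuations $0$ and $k-1$, so we may assume that $v(\alpha_p)=(k-1)/2$. The values of $\psi_t$ are roots of unity. By~\eqref{satake} and~\eqref{mu}, the Satake parameters of $\Pi^{(t)}$ at a prime $\fp\mid p$ of residue degree $h$ thus have valuations
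\[
h\,(n+2-2i)\frac{k-1}2=h\Bigl(\mu_i+\frac{2r+1-2i}2\Bigr),\qquad1\le i\le2r .
\]
This is~\eqref{orddef}, so the theorem of Dimitrov, Januszewski and Raghuram applies to every $\Pi^{(t)}$. For all but finitely many $\chi$ of $p$-power conductor, each factor on the right of~\eqref{brauer} is then finite and non-zero at $s=\frac12$. This proves the first assertion. The second follows by taking $\rho$ trivial and $p\nmid A$.
\end{proof}

\end{document}
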